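\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,textwidth=140mm,textheight=220mm]{geometry}
\usepackage{hyperref}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}{Corollary}[main]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=2.5em,itemsep=2pt}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\Lc}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Jac}{Jac}
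\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Convergence and divergence of complete systems of formal first integrals of foliation germs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a germ of holomorphic vector field at $0\in\C^3$ with two
independent formal first integrals has two independent holomorphic first
integrals. This answers a question of Cerveau. The result holds for every
foliation germ of codimension two at $0\in\C^n$, with no assumption on its
singularities: all formal first integrals factor through one holomorphic map
to a normal surface germ. This extension of the Mattei--Moussu theorem is
optimal. We give an explicit polynomial foliation by curves of $\C^4$ with
three independent formal first integrals and no non-constant holomorphic one
at the origin. In every codimension, formal complete integrability makes the
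graph of the foliation analytic, so that the leaves are analytic and their
counts are bounded, and convergence holds when the first integrals are
equidimensional. For meromorphic first integrals, convergence already fails
in $\C^3$.
\end{abstract}

\section{Introduction and main results}

Let $\F$ be a germ of singular holomorphic foliation at $0\in\C^n$, of
dimension $p\geq1$ and codimension $q=n-p\geq1$. A \emph{holomorphic},
respectively \emph{formal}, \emph{first integral} is an element of
$\Oc_n=\C\{x\}$, respectively $\Oh_n=\C[[x]]$, annihilated by all vector
fields tangent to $\F$. \emph{Meromorphic} and \emph{formal meromorphic}
first integrals are defined in the same way in the two fields of fractions.
First integrals $u_1,\dots,u_q$ are \emph{independent} if
$du_1\wedge\dots\wedge du_q\neq0$, and $\F$ is \emph{completely
integrable}, in any of the four senses, if it has $q$ independent first
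integrals of that kind.

For $q=1$, formal integrability implies holomorphic integrability, by a
theorem of Mattei and Moussu \cite[Th\'eor\`eme~A]{MM80}; the meromorphic
analogue is due to Cerveau and Mattei \cite{CM82}. For $q\geq2$, Malgrange
\cite{Mal77} proved convergence when the $du_j$ generate the same module as
$q$ convergent $1$-forms whose exterior product vanishes only in codimension
at least two. This hypothesis excludes even the linear vector field
$x_1\partial_{x_1}+x_2\partial_{x_2}-x_3\partial_{x_3}$. Cerveau asked
whether one or two formal first integrals of a vector field at $0\in\C^3$
give rise to holomorphic ones. Belotto da Silva, Klime\v s, Rebelo and Reis
\cite{BKRR21} showed that one is not enough, and left open whether two
independent formal first integrals yield even a single holomorphic one; see
also \cite[Question~11.6.24]{Sca16}. Ardila \cite[Theorem~3.3.1]{Ard15}
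settled the problem for a generic class of vector fields. We show that the
theorem of Mattei and Moussu extends to all germs of codimension two, and
that it fails in every codimension $q\geq3$.

\paragraph{Graphs and leaf counts.}
Our starting point is the theorem of Reis and Sc\'ardua
\cite[Theorem~D]{RS26} that a non-dicritical germ at $0\in\C^2$ has a
holomorphic first integral exactly when its graph is analytic. We use the
following variant of their notion, in which the analytic closure replaces
the topological one.

\begin{definition}\label{def:graph}
The \emph{graph} $Z$ of $\F$ is the smallest analytic germ at the origin of
$\C^n\times\C^n$ which contains, for some representative of $\F$, the germ
of the set of pairs of points on a common leaf. We say that $\F$ has an
\emph{analytic graph} if $\dim Z=n+p$, the least possible value. We put
$Z_0=\{y:(0,y)\in Z\}$.
\end{definition}

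\begin{main}\label{thm:graph}
\begin{enumerate}
\item If $\F$ has $q$ independent formal meromorphic first integrals, then
it has an analytic graph.
\item Let $\F$ have an analytic graph, and let $U$ be a sufficiently small
ball about $0$. Then every leaf in $U$ is closed in $U\setminus\sing(\F)$,
and its closure in $U$ is analytic of dimension $p$. The number of points
in which a leaf meets a given compact subset of a transverse section is
bounded independently of the leaf.
\end{enumerate}
\end{main}

Thus the equivalence relation defined by formal first integrals has a
convergent component, even when the integrals diverge. Part~(a) comes from
Gabrielov's rank theorem \cite{Gab73,BCR21}, applied to the flows of the
tangent vector fields. Convergence statements related to that theorem
already play a role in \cite{Mal77,CM82}.

\paragraph{Codimension two.}
The following notion expresses that the formal theory of first integrals
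reduces completely to the convergent one.

\begin{definition}\label{def:primitive}
A \emph{primitive first integral} of $\F$ is a holomorphic germ
$F_0\colon(\C^n,0)\to(Y,o)$ of generic rank $q$, with $Y$ normal of
dimension $q$, such that $F_0^*$ identifies $\Oc_{Y,o}$ with the ring of
holomorphic first integrals and $\Oh_{Y,o}$ with the ring of formal first
integrals.
\end{definition}

\begin{main}\label{thm:two}
A germ of holomorphic foliation of codimension two at $0\in\C^n$ with two
independent formal first integrals admits a primitive first integral.
\end{main}

\begin{maincor}\label{cor:three}
Let $X\neq0$ be a germ of holomorphic vector field at $0\in\C^3$ with
independent formal first integrals $\hat f,\hat g$. For every $k$, it has
independent holomorphic first integrals with the same $k$-jets as $\hat f$
and $\hat g$.
\end{maincor}

The surface $Y$ may be singular: for
$x_1\partial_{x_1}+x_2\partial_{x_2}-kx_3\partial_{x_3}$, $k\geq2$, it is
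the cone over the rational normal curve of degree $k$. In codimension two
there is no topological criterion for complete integrability \cite{PR14},
and our proof uses neither holonomy groups nor a reduction of the
singularities of $\F$. It constructs the space of leaves as a neighbourhood
of a compact curve in a complex surface. The formal first integrals then
force this curve to be contractible.

\paragraph{Equidimensional first integrals.}
In arbitrary codimension we have the following counterpart of
\cite[Theorem~D]{RS26}, in which the condition on $Z_0$ takes the place of
non-dicriticality.

\begin{main}\label{thm:equi}
The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\F$ has $q$ formal first integrals, vanishing at $0$, which generate
an ideal of height $q$.
\item $\F$ has an analytic graph and $\dim Z_0=p$.
\item $\F$ admits a primitive first integral $F_0$ with
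$\dim F_0^{-1}(o)=p$.
\end{enumerate}
In this case every meromorphic first integral is a quotient of holomorphic
first integrals.
\end{main}

For $q=1$, condition (i) only asks for a non-constant formal first integral,
and we recover the theorem of Mattei and Moussu.

\paragraph{Divergence.}
Outside these two situations, convergence can fail even when all the leaves
are algebraic.

\begin{main}\label{thm:div}
\begin{enumerate}
\item Let $\beta=\prod_{j=1}^9(a+jb)$. The foliation by curves of\/ $\C^4$,
with coordinates $(a,b,w,z)$, defined by the rational first integrals
\[
\frac{a^3+w\beta}{a^2b+\beta},\qquad\frac{b^3+w\beta}{a^2b+\beta},\qquad
z\,\frac{(a+b)^2}{a+2b}
\]
has, at the origin, three independent formal first integrals and no
non-constant holomorphic first integral.
\item There is a germ of foliation by curves at $0\in\C^3$ which has two
independent formal meromorphic first integrals, but does not have two
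independent meromorphic first integrals.
\end{enumerate}
\end{main}

\begin{maincor}\label{cor:table}
Let $1\leq q<n$. Formal complete integrability implies holomorphic complete
integrability for all germs of codimension $q$ at $0\in\C^n$ if and only if
$q\leq2$. The corresponding implication for meromorphic first integrals
holds if and only if $q=1$.
\end{maincor}

The threshold $q=2$ parallels the one in Zariski's form of Hilbert's
fourteenth problem \cite{Zar54}, and the example in (a) is inspired by the
counterexamples of Rees \cite{Ree58} and Nagata \cite{Nag59}. The divergence
comes from curves of self-intersection zero which carry many formal
meromorphic functions \cite{HM68} but have pseudoconcave neighbourhoods
\cite{Ued83}, a contrast discussed in \cite[Section~2]{CLPT18}.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} states the classical results that we use.
Theorems~\ref{thm:graph}, \ref{thm:two}, \ref{thm:equi} and~\ref{thm:div}
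are proved, with their corollaries, in Sections~\ref{sec:graph},
\ref{sec:two}, \ref{sec:equi} and~\ref{sec:div} respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ranks of analytic maps}

We use freely that the completion of an analytic local algebra is faithfully
flat over it, has the same dimension, and is reduced, a domain or normal
whenever the algebra is so.

Let $\psi\colon M\to(\C^k,0)$ be a holomorphic germ of generic rank $r$,
where $M$ is a reduced irreducible germ. The \emph{Zariski closure} of
$\psi$ is the irreducible germ $A$ defined by $\ker\psi^*$. If $\hat\psi^*$
is the induced map of completions, then
\begin{equation}\label{eq:ranks}
r\leq\dim\bigl(\Oh_k/\ker\hat\psi^*\bigr)\leq\dim A .
\end{equation}
Gabrielov's rank theorem \cite{Gab73,BCR21} states that \emph{if the first
inequality is an equality, then so is the second}.

\begin{lemma}\label{lem:rank}
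\begin{enumerate}
\item If $\dim A=r$, then $\Oh_A\to\Oh_M$ is injective. In particular, a map
of irreducible germs whose generic rank is the dimension of its target is
injective on formal functions.
\item Suppose that $\ker\hat\psi^*$ contains series $G_1,\dots,G_c$, with
$c\geq k-r$, but not all the $c\times c$ minors of their Jacobian matrix.
Then $\dim A=r=k-c$, and $\ker\hat\psi^*$ is a minimal prime of
$(G_1,\dots,G_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ideal $(\ker\psi^*)\Oh_k$ is prime, of dimension $r$, and is
contained in $\ker\hat\psi^*$. By \eqref{eq:ranks} the two coincide.

(b) Let $\mathfrak p$ be a prime with
$(G_1,\dots,G_c)\subset\mathfrak p\subset\ker\hat\psi^*$. By the hypothesis
on the minors, the $G_j$ are linearly independent modulo the square of the
maximal ideal in the regular local ring $(\Oh_k)_{\mathfrak p}$. Hence
$\mathfrak p$ has height at least $c$. By \eqref{eq:ranks},
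$\ker\hat\psi^*$ has height at most $k-r\leq c$. So
$\mathfrak p=\ker\hat\psi^*$, $c=k-r$, and Gabrielov's theorem applies.
\end{proof}

\subsection{Flows and slices}

The germ $\F$ is given by a saturated involutive module $T\F$ of vector
fields, of rank $p$; its singular set has codimension at least two. For
generically independent $X_1,\dots,X_p\in T\F$, put
\[
\Theta(x,\tau)=\exp(\tau_1X_1)\circ\dots\circ\exp(\tau_pX_p)(x),\qquad
(x,\tau)\in(\C^n\times\C^p,0).
\]
A \emph{slice} is a smooth germ $\Pi\ni0$ of dimension $q$ at whose general
point $\F$ is regular and transverse to $\Pi$. Given a slice, we choose the
$X_i$ independent at its general point. The restriction $\Theta_\Pi$ of
$\Theta$ to $\Pi\times\C^p$ then has generic rank $n$.

\begin{lemma}\label{lem:flow}
\begin{enumerate}
\item Every formal meromorphic first integral $u$ satisfies
$u(\Theta(x,\tau))=u(x)$.
\item Restriction to a slice is injective on formal first integrals and
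preserves their independence.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $X\in T\F$ we have $u\circ\exp(\tau X)=\sum_k\tau^kX^ku/k!=u$ in
$(\Frac\Oh_n)[[\tau]]$. Apply this $p$ times. (b) By (a),
$u\circ\Theta_\Pi=u|_\Pi$. Pull-back by $\Theta_\Pi$ is injective on formal
functions, by Lemma~\ref{lem:rank}(a), and hence on formal differential
forms, since the Jacobian of $\Theta_\Pi$ is not zero.
\end{proof}

\subsection{Quotients and neighbourhoods of curves}

We shall need the following four results.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} \emph{Quotients} \cite{Kau69,Suz74}. Let $N$ be a normal
complex space and $R\subset N\times N$ an equivalence relation which is a
closed analytic subset, and whose projections are open with discrete fibres.
Then $N/R$, with the sheaf of invariant functions, is a normal complex
space, and $N\to N/R$ is an open holomorphic map.
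\item\label{S2} \emph{Contractions} \cite{Gra62,Gra60}. A connected compact
curve $D$ in a smooth surface, with negative definite intersection matrix,
can be contracted to a normal point $(Y,o)$. The ring $\Oc_{Y,o}$ consists
of the germs of holomorphic functions along $D$, and
$\Oh_{Y,o}=\varprojlim H^0(\Oc_{kD})$.
\item\label{S3} \emph{Ueda's alternative} \cite[Theorems~1 and~3]{Ued83}.
Let $C$ be a smooth compact curve with trivial normal bundle in a smooth
surface. Then $C$ has a neighbourhood $V$ such that either $C$ is the zero
set of a holomorphic function on $V$, or $V\setminus C$ carries a strictly
plurisubharmonic function tending to $+\infty$ at $C$.
\item\label{S4} \emph{Pseudoconcavity.} Let $C$ be a connected compact curve
in a smooth surface $S$, with a plurisubharmonic function as in \ref{S3}.
Then any three germs of meromorphic functions along $C$ are algebraically
dependent \cite{And63}. If moreover $S$ is compact and $S\setminus C$
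contains no compact curve, then $S\setminus C$ is Stein \cite{Gra58}. In
that case $H^1_c(S\setminus C,\Lc)=0$ for every line bundle $\Lc$ on $S$
\cite{Ser55}, so that every germ along $C$ of holomorphic section of $\Lc$
extends to $S$.
\end{enumerate}

\section{Analytic graphs: proof of Theorem~\ref{thm:graph}}\label{sec:graph}

The germ $\Gamma(x,\tau)=(x,\Theta(x,\tau))$ has generic rank $n+p$.

\begin{lemma}\label{lem:Z}
The graph $Z$ is the Zariski closure of\/ $\Gamma$. If $U$ is a small ball,
a representative of $Z$ in $U\times U$ contains all pairs of points on a
common leaf in $U$. If $\dim Z=n+p$, then $u(x)=u(y)$ in $\Oh_Z$ for every
formal first integral $u$.
\end{lemma}

\begin{proof}
The set $U^\circ=U\setminus\sing(\F)$ is connected. The pairs of nearby
points on a common plaque form a germ $P$ of smooth manifold, of dimension
$n+p$, along the diagonal of $U^\circ$. For general $x$ close to $0$, the
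map $\Gamma$ parametrizes $P$ near $(x,x)$. Hence a function $g$ vanishing
on the pairs of points on a common leaf satisfies $g\circ\Gamma=0$.
Conversely, let $g$ be holomorphic on $U\times U$ with $g\circ\Gamma=0$.
Then $g$ vanishes on $P$, by connectedness. So $g(x,\cdot)$ vanishes on the
plaque through $x$, and hence on the whole leaf. Applying this to generators
of $\ker\Gamma^*$ proves the first two assertions. The last one follows from
Lemmas~\ref{lem:flow}(a) and~\ref{lem:rank}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
(a) Let $u_j=a_j/b_j$, $1\leq j\leq q$, be independent formal meromorphic
first integrals. By Lemma~\ref{lem:flow}(a), the series
$G_j(x,y)=b_j(x)a_j(y)-a_j(x)b_j(y)$ lie in $\ker\hat\Gamma^*$. On the
diagonal, that is, for $\tau=0$, we have
$\partial G_j/\partial y_k=b_j^2\,\partial u_j/\partial x_k$, a matrix of
rank $q=2n-(n+p)$. Lemma~\ref{lem:rank}(b) gives $\dim Z=n+p$.

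(b) Represent $Z$ by a closed analytic subset of $U\times U$ of pure
dimension $n+p$, and let $\rho=(\rho_1,\rho_2)\colon Z'\to Z$ be its
normalization. Fix a leaf $L$ and $x\in L$. Holonomy along a path in $L$
from $x$ to $y$ defines a smooth germ at $(x,y)$, of dimension $n+p$, made
of pairs of points on a common leaf. This germ is a branch of $Z$, and so
determines a point $z\in Z'$. Near $z$ the fibre $\rho_1^{-1}(x)$ is smooth,
and $\rho_2$ maps it isomorphically onto the plaque through $y$. The point
$z$ moves continuously with the end of the path, so all these points lie in
one irreducible component of $\rho_1^{-1}(x)$. The image of this component
is an irreducible analytic set $B\subset U$ of dimension $p$ containing $L$.
By irreducibility $B$ is tangent to $\F$. Thus $B\setminus\sing(\F)$ is
connected and is locally a plaque, and it equals $L$.

Let $K$ be a compact subset of a transverse section $\Sigma$, and
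$x\in L\cap K$. Each $y\in L\cap K$ gives an isolated point $z$ of the fibre
over $x$ of $\rho_1\colon\rho_2^{-1}(\Sigma)\to U$, and $z$ lies in the
compact set $\rho^{-1}(K\times K)$. On a compact semianalytic neighbourhood
of that set, the number of connected components of the fibres is bounded
\cite[Theorem~3.14]{BM88}. This bounds $\#(L\cap K)$.
\end{proof}

\section{Codimension two: proof of Theorem~\ref{thm:two}}\label{sec:two}

In this section $q=2$, and $\F$ has independent formal first integrals
$\hat f,\hat g$, which we take to vanish at $0$.

\subsection{Reduction to a surface}

A point of a slice $\Pi$ at which $\F$ is regular is a \emph{fold point} if
some local submersion defining $\F$ restricts to
$(y_1,y_2)\mapsto(y_1,y_2^2)$ in suitable coordinates on $\Pi$. The
\emph{fold involution} $(y_1,y_2)\mapsto(y_1,-y_2)$ preserves each plaque.
Part~(b) of the next lemma adapts the extension argument of Mattei and
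Moussu \cite{MM80}.

\begin{lemma}\label{lem:slice}
\begin{enumerate}
\item There is a slice $\Pi$ with $\Pi\cap\sing(\F)\subset\{0\}$, all but
countably many points of which are points of transversality or fold points.
\item If $\varphi\in\Oc_\Pi$ is invariant under the involutions at all fold
points close to $0$, then $\varphi$ is the restriction of a holomorphic
first integral.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\sigma_0\colon\C^2\to\C^n$ be a linear embedding whose image meets
the tangent cone of $\sing(\F)$ at most in $0$. Let $\mathcal H$ be the
affine space of maps $\sigma=\sigma_0+\eta$, where $\eta$ is polynomial with
terms of degrees $2$, $3$ and $4$. Each $\sigma$ parametrizes a smooth germ
which avoids $\sing(\F)\setminus\{0\}$. At a point $y\neq0$ every $2$-jet
occurs: take $\eta=\ell^2\eta'$, with $\ell$ linear, $\ell(y)\neq0$ and
$\deg\eta'\leq2$. Among the $2$-jets of maps $\C^2\to\C^2$, those which are
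neither invertible nor folds form a subset of codimension two. Consequently
the pairs $(y,\sigma)$, with $y\neq0$ and $\sigma(y)$ regular, for which a
submersion defining $\F$ composed with $\sigma$ has such a jet at $y$, form
an analytic set of dimension at most $\dim\mathcal H$. By Sard's theorem its
fibre over almost every $\sigma$ is countable.

(b) Choose coordinates in which $\Pi$ is a coordinate plane, and a small
sphere $K\subset\Pi$ about $0$ avoiding the countable exceptional set. At
each point of $K$, the function $\varphi$ is the restriction of a unique
germ of first integral. These germs define a holomorphic function on a
neighbourhood of $K$ in $\C^n$, which contains the product of a spherical
shell in $\Pi$ by a polydisc in $\C^{n-2}$. By Hartogs' theorem with
parameters, it extends to the product of the ball by the polydisc. The
extension is a first integral by the identity principle.
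\end{proof}

We fix such a slice, and use the same letter for a formal first integral and
its restriction to $\Pi$. By Lemma~\ref{lem:flow}(b),
$\Jac(\hat f,\hat g)\neq0$ in $\Oh_\Pi$. In particular,
$t_1\mapsto\hat f$, $t_2\mapsto\hat g$ embeds $\C(t_1,t_2)$ in
$\Frac\Oh_\Pi$. The formal map $(\hat f,\hat g)$ may contract curves; we
first remove this defect by blowing up.

\begin{lemma}\label{lem:model}
There are a smooth algebraic surface $Q$, obtained from $\C^2$ by blow-ups
over the origin, and a proper modification $\pi\colon N\to\Pi$, with $N$
normal and $\pi$ an isomorphism outside $E=\pi^{-1}(0)$, with the following
properties.
\begin{enumerate}
\item For each $e\in E$, the ring $\Oh_{N,e}$ dominates the local ring of a
closed point $\kappa(e)\in Q$, and $\m_{\kappa(e)}\Oh_{N,e}$ is primary to
the maximal ideal.
\item Either $E$ is a point, or there are formal first integrals
$u_0,\dots,u_m$, vanishing at $0$, such that $[u_0:\dots:u_m]$ is
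non-constant on each component of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\in\Oh_\Pi$ be a common prime factor of $\hat f$ and $\hat g$. The
valuation $\ord_h$ of $\C(t_1,t_2)$ is centred at the origin. Blow up its
centre repeatedly, as long as this is a closed point. Let $\xi,\eta$ be
regular parameters at one centre, with $0<\ord_h\xi\leq\ord_h\eta$. If the
next centre is a closed point, it has regular parameters $\xi,\eta/\xi-c$,
with $c\in\C$, and
\[
\Jac(\xi,\eta/\xi-c)=\Jac(\xi,\eta)/\xi .
\]
These Jacobians, taken in coordinates of $\Pi$, are nonzero elements of the
valuation ring $(\Oh_\Pi)_{(h)}$, and their orders decrease strictly. Hence
the process stops. Treating the finitely many $h$ in turn, and blowing up at
least once, we obtain a surface $Q$ on which every $\ord_h$ is centred at a
curve.

The surface $Q$ is the blow-up of an ideal $(P_0,\dots,P_m)$ of
$\C[t_1,t_2]$ whose zero set is the origin. Put
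$u_j=P_j(\hat f,\hat g)=\hat h\,\hat a_j$, where the $\hat a_j\in\Oh_\Pi$
have no common factor. The ideal $J$ which they generate contains a power of
$\m_\Pi$. So it is also generated by polynomials $a_j$ with
$a_j-\hat a_j\in\m_\Pi J$. Let $N$ be the normalized blow-up of
$(a_0,\dots,a_m)$. The map $N\to\Pi\times\Pp^m$ is finite. At $e\in E$, some
$a_i$ generates $J\Oh_{N,e}$, and then
\[
u_j/u_i=\hat a_j/\hat a_i\equiv a_j/a_i\pmod{\m_\Pi\Oh_{N,e}} .
\]
This proves (b). It also shows that $\Oh_{N,e}$ contains the ring of the
$i$-th affine chart of $Q$, and so dominates the local ring of a closed
point $\kappa(e)$.

Suppose that a prime $\mathfrak q$ of height one of $\Oh_{N,e}$ contains
$\m_{\kappa(e)}$, and let $\mathfrak p=\mathfrak q\cap\Oh_\Pi$. Then
$\hat f,\hat g\in\mathfrak p$. If $\mathfrak p$ is maximal, then
$\mathfrak q$ contains $\m_\Pi$ and all the $a_j/a_i-(a_j/a_i)(e)$, contrary
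to the finiteness of $N\to\Pi\times\Pp^m$. Otherwise $\mathfrak p=(h)$ for
one of the above factors. The valuation ring $(\Oh_\Pi)_{(h)}$ is then the
intersection of $(\Oh_{N,e})_{\mathfrak q}$ with $\Frac\Oh_\Pi$. Hence
$\ord_h$ is centred at the closed point $\kappa(e)$, contrary to the choice
of $Q$.
\end{proof}

\subsection{The convergent equivalence relation}

Let $M$ be an irreducible germ. We call a pair of holomorphic germs
$\alpha_1,\alpha_2\colon M\to(\Pi,0)$ \emph{admissible} if both have generic
rank two and $u\circ\alpha_1=u\circ\alpha_2$ for every formal first integral
$u$. An irreducible germ in $(\Pi\times\Pi,0)$ is \emph{admissible} if the
pair of its projections is.

\begin{lemma}\label{lem:adm}
\begin{enumerate}
\item There are finitely many admissible germs, and they have dimension two.
Their union $R_0$ contains the image of every admissible pair.
\item $R_0$ is symmetric and contains the diagonal, as well as the graph of
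the involution at every fold point close to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\psi=(\alpha_1,\alpha_2)$ be admissible. Then $\ker\hat\psi^*$
contains $\hat f(x)-\hat f(y)$ and $\hat g(x)-\hat g(y)$. It does not
contain their Jacobian with respect to $x$, because $\hat\alpha_1^*$ is
injective. By Lemma~\ref{lem:rank}(b), the Zariski closure $A$ of $\psi$ has
dimension two, and by Lemma~\ref{lem:rank}(a) it is admissible. The
completed ideal of $A$ is one of the finitely many minimal primes of
$(\hat f(x)-\hat f(y),\,\hat g(x)-\hat g(y))$. This applies in particular to
the inclusion of an admissible germ.

(b) The first two assertions are clear. By Lemma~\ref{lem:Z}, the graph of a
fold involution close to $0$ lies in an irreducible representative $A$ of
one of the components of the germ $Z\cap(\Pi\times\Pi)$. The images of both
projections of $A$ then have interior points, so these projections have
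generic rank two. By Theorem~\ref{thm:graph}(a) and Lemma~\ref{lem:Z}, $A$
is admissible.
\end{proof}

Let $R\subset N\times N$ be the strict transform of $R_0$, that is, the
closure of the preimage of $R_0\cap(\Pi\setminus\{0\})^2$.

\begin{proposition}\label{prop:R}
After $N$ is replaced by a smaller neighbourhood of $E$, the set $R$ is an
equivalence relation whose projections are open with discrete fibres.
\end{proposition}

\begin{proof}
Let $A$ be a branch of $R$ at $(e,e')\in E\times E$. The rings $\Oh_{N,e}$
and $\Oh_{N,e'}$ embed in $\Oh_A$, and by admissibility they induce the same
embedding of $\C(t_1,t_2)$ in $\Frac\Oh_A$. Thus $\Oh_A$ dominates the local
rings of both $\kappa(e)$ and $\kappa(e')$. Since $Q$ is separated,
$\kappa(e)=\kappa(e')$. By Lemma~\ref{lem:model}(a), the ideals $\m_e\Oh_A$
and $\m_{e'}\Oh_A$ have the same radical. Their sum is the maximal ideal, so
both projections of $A$ are finite. Hence, for $N$ small, the projections of
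$R$ have discrete fibres. They are open because $R$ has pure dimension two
and $N$ is normal.

The relation is reflexive and symmetric. To prove transitivity, consider
\[
R_2=\{(x,y,z)\in N^3:\ (x,y)\in R,\ (y,z)\in R\}.
\]
By base change, its three projections to $N$ are open with discrete fibres.
Therefore each branch of $R_2$ at a point of $E^3$ has dimension two, and
$(\pi(x),\pi(z))$ is an admissible pair on it. By Lemma~\ref{lem:adm}(a),
$(\pi(x),\pi(z))\in R_0$ on this branch. Since $x,z\notin E$ on a dense
subset of the branch, $(x,z)\in R$ on all of it. As $E^3$ is compact, this
holds on $R_2$ once $N$ is small enough.
\end{proof}

\subsection{The space of leaves and its contraction}

By \ref{S1} we have a normal surface $Y'=N/R$ and an open map
$\varpi\colon N\to Y'$ with discrete fibres. The set $Y'_0=\varpi(E)$ is a
point or a connected compact curve.

\begin{lemma}\label{lem:descent}
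Let $u$ be a formal first integral and $y\in Y'_0$. There is
$u_y\in\Oh_{Y',y}$ such that $u=u_y\circ\varpi$ in $\Oh_{N,e}$ for every
$e\in E$ over $y$.
\end{lemma}

\begin{proof}
The extension $A=\Oh_{Y',y}\subset B=\Oh_{N,e}$ is a finite extension of
normal domains, with fields of fractions $K\subset K'$. The reduced ring
associated with $B\otimes_AB$ is $\Oh_{R,(e,e)}$. By admissibility,
$u\otimes1-1\otimes u$ is therefore nilpotent, and it vanishes in the
reduced ring $K'\otimes_KK'$. Hence $u\in K\cap B=A$. The elements of $A$
obtained from two points $e,e'$ over $y$ agree in $\Oh_{R,(e,e')}$, into
which $A$ injects.
\end{proof}

\begin{proposition}\label{prop:Y}
There is a holomorphic germ $G_0\colon(\Pi,0)\to(Y,o)$ of generic rank two,
with $Y$ a normal surface, such that
\[
G_0^*\Oc_{Y,o}=\{\varphi\in\Oc_\Pi:\ \varphi(x)=\varphi(y)\text{ on }R_0\},
\]
and $G_0^*\Oh_{Y,o}$ contains the restriction of every formal first
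integral.
\end{proposition}

\begin{proof}
The ring on the right is the ring of germs of holomorphic functions on $Y'$
along $Y'_0$. If $E$ is a point, take $Y=Y'$ and apply
Lemma~\ref{lem:descent}. Suppose that $E$ is a curve.

\emph{Step 1: smooth models.} Shrink $N$ and $Y'$ if necessary. Let
$\widetilde Y\to Y'$ be a resolution in which the preimage $D$ of $Y'_0$ has
smooth components $D_1,\dots,D_r$; the curve $D$ is compact and connected.
Let $\widetilde N\to N$ be a resolution on which $\varpi$ lifts to a
holomorphic map $\tilde\varpi\colon\widetilde N\to\widetilde Y$, and let
$\widetilde E$ be the preimage of $E$. Since $\varpi$ is open and
$\widetilde N\to N$ is proper, $\tilde\varpi(\widetilde E)=D$. For each $i$
choose a component $E_i$ of $\widetilde E$ which is mapped onto $D_i$, and
let $e_i$ be its multiplicity in $\tilde\varpi^*D_i$. We may assume that
$E_1$ is the strict transform of a component of $E$.

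\emph{Step 2: formal functions along $D$.} For each $k\geq1$, pull-back
gives a morphism of coherent sheaves
\[
\Oc_{kD}\longrightarrow\bigoplus_i\tilde\varpi_*\Oc_{ke_iE_i}.
\]
It is injective, because pull-back multiplies the order along $D_i$ by
$e_i$. A formal first integral $u$ defines a global section of the target,
since $\m_\Pi$ is nilpotent in each $\Oc_{ke_iE_i}$. By
Lemma~\ref{lem:descent}, the class of this section in the cokernel vanishes
in every completed stalk, so it is zero. Thus $u$ determines an element
$u^\flat\in\varprojlim H^0(\Oc_{kD})$, with
$e_i\ord_{D_i}u^\flat=\ord_{E_i}u$.

\emph{Step 3: $D$ is negative definite.} Let $u,u'$ be general linear
combinations of the $u_j$ of Lemma~\ref{lem:model}(b). Then $u^\flat$ and
$u'^\flat$ have the same order $m_i>0$ along each $D_i$. Put
$D_u=\sum m_iD_i$. Each of $u^\flat,u'^\flat$ induces a nonzero section of
$\Oc(-D_u)|_{D_i}$, so that $D_u\cdot D_i\leq0$ for every $i$. The quotient
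of the two sections on $D_1$ is non-constant, because $u/u'$ is non-constant
on $E_1$. Hence $D_u\cdot D_1<0$. For real numbers $c_i$,
\[
\Bigl(\sum_ic_im_iD_i\Bigr)^2=\sum_ic_i^2m_i\,D_u\cdot D_i
-\sum_{i<j}(c_i-c_j)^2m_im_j\,D_i\cdot D_j .
\]
As $D$ is connected, this is negative unless all the $c_i$ vanish.

\emph{Step 4: contraction.} Contract $D$ to $(Y,o)$ by \ref{S2}. Then
$\Oc_{Y,o}$ is the ring in the statement, and its inclusion in $\Oc_\Pi$
defines $G_0$, which has generic rank two. For a formal first integral $u$,
\ref{S2} identifies $u^\flat$ with an element $\hat\varphi\in\Oh_{Y,o}$. The
series $u-\hat\varphi\circ G_0\in\Oh_\Pi$ vanishes to infinite order along
$E_1$, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Embed $(Y,o)$ in some $(\C^k,0)$. By Lemmas~\ref{lem:adm}(b)
and~\ref{lem:slice}(b), the components of $G_0$ extend to holomorphic first
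integrals, which form a germ $F_0\colon(\C^n,0)\to(\C^k,0)$. The equations
of $Y$, composed with $F_0$, are first integrals vanishing on $\Pi$. They
vanish identically by Lemma~\ref{lem:flow}(b), so $F_0$ takes its values in
$Y$. It has generic rank two, and $F_0^*$ is injective on $\Oh_{Y,o}$ by
Lemma~\ref{lem:rank}(a).

Let $u$ be a formal first integral. By Proposition~\ref{prop:Y},
$u|_\Pi=\hat\varphi\circ G_0$ with $\hat\varphi\in\Oh_{Y,o}$, and
Lemma~\ref{lem:flow}(b) gives $u=\hat\varphi\circ F_0$. If $u$ is
holomorphic, then $u(x)=u(y)$ on $R_0$ by the definition of admissibility,
so that $\hat\varphi\in\Oc_{Y,o}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Apply Theorem~\ref{thm:two} to the foliation defined by $X$. Write $\hat f$
and $\hat g$ as formal functions of $F_0$ and truncate these functions at a
high order. Independence persists, since it is detected by finite jets.
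\end{proof}

\section{Equidimensional first integrals: proof of
Theorem~\ref{thm:equi}}\label{sec:equi}

(iii)$\Rightarrow$(i). Compose $F_0$ with a system of parameters of
$\Oc_{Y,o}$.

(i)$\Rightarrow$(ii). The given first integrals $u_j$ restrict to a system
of parameters on a general $q$-plane, so they are independent. By
Theorem~\ref{thm:graph}(a) the graph is analytic, and $u_j(x)=u_j(y)$ in
$\Oh_Z$ by Lemma~\ref{lem:Z}. Setting $x=0$, we see that the $u_j$ vanish in
$\Oh_{Z_0}$, so that $\dim Z_0\leq p$. The reverse inequality holds because
$Z_0$ is cut out in $Z$ by $n$ equations.

(ii)$\Rightarrow$(iii). Choose a $q$-plane $\Pi\not\subset\sing(\F)$ with
$\Pi\cap Z_0=\{0\}$ as germs. The projection
$Z\cap(\C^n\times\Pi)\to\C^n$ is finite. Hence the plaques near $0$ meet
$\Pi$ in isolated points, and $\Pi$ is a slice. Let
$V\subset Z\cap(\C^n\times\Pi)$ be the Zariski closure of
$(y,\tau)\mapsto(\Theta_\Pi(y,\tau),y)$. The domain
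$\Oc_V\subset\C\{y,\tau\}$ contains $\Oc_\Pi$ and is a finite extension of
$\Oc_n$, say of degree $d$. By Lemma~\ref{lem:rank}(a), $\Oh_V$ injects into
$\C[[y,\tau]]$. So Lemma~\ref{lem:flow}(a) gives
\begin{equation}\label{eq:V}
u=u|_\Pi\quad\text{in }\Oh_V,\qquad\text{for every formal first integral }u.
\end{equation}

Since $\Oc_n$ is normal, we have a trace map $\tr\colon\Oc_V\to\Oc_n$. The
pull-back of $X\in T\F$ by $\Theta_\Pi$ is a meromorphic vector field
tangent to the sets $\{y=\mathrm{const}\}$. Hence the unique extension of
the derivation $X$ to $\Frac\Oc_V$ annihilates $\Oc_\Pi$. Derivations
commute with the trace, so $\tr(\Oc_\Pi)$ is contained in the ring $A$ of
holomorphic first integrals. By Newton's formulas, the non-leading
coefficients $c_{jk}$ of the characteristic polynomials of the coordinates
$y_j$ belong to $A$. They vanish at $0$, since the fibre of $V$ over $0$ is
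the origin. Setting $\tau=0$ we obtain
\[
y_j^d+\sum_{k=1}^d(c_{jk}|_\Pi)\,y_j^{d-k}=0 .
\]
Thus $\Oc_\Pi$ is finite over $\C\{c_{jk}\}$, and so is $A$, which embeds in
$\Oc_\Pi$ by restriction. It follows that $A=\Oc_{Y,o}$ for a germ $Y$ of
dimension $q$. This germ is normal, because $A$ is the intersection of
$\Oc_n$ with the field of meromorphic first integrals. The inclusion
$A\subset\Oc_n$ defines a germ $F_0$ whose restriction to $\Pi$ is finite.
Hence $F_0$ has generic rank $q$, its fibre over $o$ has dimension $p$, and
$\hat A$ injects into $\Oh_n$.

Let $\varphi_1,\dots,\varphi_r$ generate $\Oc_\Pi$ as an $A$-module, and let
$u$ be a formal first integral. Then $u|_\Pi=\sum(\alpha_i|_\Pi)\varphi_i$
with $\alpha_i\in\hat A$. By \eqref{eq:V}, $u=\sum\alpha_i\varphi_i$ in
$\Oh_V=\Oc_V\otimes_{\Oc_n}\Oh_n$. Taking traces gives
$u=d^{-1}\sum\alpha_i\tr(\varphi_i)\in\hat A$. So $F_0$ is primitive.

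Finally, let $u$ be a meromorphic first integral. The germ
$u\circ\Theta_\Pi$ does not depend on $\tau$, so it lies in $\Frac\Oc_\Pi$.
As $\Oc_\Pi$ is finite over $A$, there is a nonzero $\alpha\in A$ with
$\alpha u\in\Oc_\Pi\subset\Oc_V$. Then $\alpha u$ is integral over $\Oc_n$,
hence holomorphic, and $\alpha u\in A$. \qed

\section{Divergent first integrals: proof of
Theorem~\ref{thm:div}}\label{sec:div}

The examples are obtained by arranging that the compact curve in the space
of leaves has self-intersection zero. The notation of this section is
independent of that of Section~\ref{sec:two}.

\subsection{Neighbourhoods of a cuspidal curve}

By a \emph{cuspidal pair} $(S,C)$ we mean a smooth surface $S$, not
necessarily compact, and a curve $C\subset S$ isomorphic to the cuspidal
cubic, whose normal bundle $N_C=\Oc(C)|_C$ has degree zero and infinite
order. Ueda's theory for such curves is developed by Koike and Uehara
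\cite{KU24}. We include a short deduction from \ref{S3} of what we need.

\begin{lemma}\label{lem:cusp}
Let $(S,C)$ be a cuspidal pair.
\begin{enumerate}
\item For some neighbourhood $V$ of $C$, there is a strictly
plurisubharmonic function on $V\setminus C$ tending to $+\infty$ at $C$.
\item A line bundle $\Lc$ with $\deg\Lc|_C\geq2$ has formal sections
$\sigma_0,\sigma_1,\sigma_2$ along $C$ such that $\sigma_1/\sigma_0$ and
$\sigma_2/\sigma_0$ have independent differentials at the general point of
$C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $V$ retracting onto $C$. The bundle $\Oc(C)|_V$ is topologically
trivial, so it comes from $H^1(V,\Oc)$ and has a sixth root. The
corresponding cyclic covering of degree six, branched along $C$, has a
single singular point, with equation $\theta^6=\eta^2-\xi^3$. This is the
cone over an elliptic curve $C_1$ associated with $\Oc(o)$, $o\in C_1$, and
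it is resolved by the total space of $\Oc(-o)$. In the resolution the
pull-back of $C$ is $6(C_1+C_2)$, where $C_2$ is a smooth rational curve
meeting $C_1$ transversally at $o$. Since $C\cdot C=0$, we have
$(C_1+C_2)\cdot C_2=0$, that is, $C_2\cdot C_2=-1$. Contract $C_2$. The
curve $C_1$ acquires a trivial normal bundle, and its complement is an
unramified covering of degree six of $V\setminus C$.

Apply \ref{S3} to $C_1$. If $C_1$ were the zero set of a holomorphic
function, the product of this function over the fibres of the covering would
have divisor $kC$ near $C$, with $k\geq1$, and $N_C$ would have finite
order. So the second alternative holds, and the sum of Ueda's function over
the fibres is as required.

(b) The dualizing sheaf of $C$ is trivial. Hence, for every $j\geq0$,
\[
H^1(C,\Lc\otimes N_C^{-j})=0,\qquad h^0(C,\Lc\otimes N_C^{-j})\geq2 .
\]
By the exact sequences
$0\to\Lc\otimes N_C^{-j}\to\Lc|_{(j+1)C}\to\Lc|_{jC}\to0$, every section of
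$\Lc|_{jC}$ extends to a formal section. Let $\sigma_0,\sigma_1$ extend two
linearly independent sections of $\Lc|_C$, and let $\sigma_2$ extend a
nonzero section of $\Lc\otimes N_C^{-1}\subset\Lc|_{2C}$. Then
$\sigma_1/\sigma_0$ is non-constant on $C$, while $\sigma_2/\sigma_0$
vanishes to order exactly one along $C$.
\end{proof}

\subsection{Cuspidal pairs as spaces of leaves}

Let $\widetilde W$ be the blow-up of the $w$-axis in $\C^3$, with
coordinates $(a,b,w)$. The group $\mu_6$ acts by multiplication on $(a,b)$,
and $W=\widetilde W/\mu_6$ is the product of $\C$ with the total space of
$\Oc_{\Pp^1}(-6)$. It has charts $(s,\tau,w)$ and $(s',\tau',w)$, where
\[
s=a/b,\quad\tau=b^6,\qquad s'=b/a,\quad\tau'=a^6 .
\]
Let $H\cong\Pp^1\times\C$ be the divisor given in these charts by $\tau=0$
and $\tau'=0$, and let $E=H\cap\{w=0\}$. Then $H\cdot E=-6$.

A \emph{presentation} of a cuspidal pair $(S,C)$ is a holomorphic map $\phi$
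from a neighbourhood of $E$ in $W$ to $S$, such that $\phi(H)\subset C$,
$\phi|_E$ is the normalization of $C$, and the critical set of $\phi$ has
codimension at least two. No hypersurface lies in a fibre of $\phi$, so
$\phi$ is open. Its fibres define a foliation near $0\in\C^3$ off the
$w$-axis, which extends across the axis to a germ $\G_\phi$ of foliation by
curves. We also write $\phi$ for the induced map on $\widetilde W$.

\begin{proposition}\label{prop:pres}
Let $\phi$ be a presentation of $(S,C)$.
\begin{enumerate}
\item Every $\mu_6$-invariant meromorphic first integral of $\G_\phi$ is the
pull-back by $\phi$ of a germ of meromorphic function along $C$.
\item Let $\Lambda$ be a divisor near $C$ and $\sigma$ a formal section of
$\Oc(\Lambda)$ along $C$. Let $m$ be a meromorphic germ at $0\in\C^3$ with
$\dv(m)\geq\phi^*\Lambda$ on $\widetilde W$. Then
$m\cdot(\sigma\circ\phi)\in\Oh_3$, and $\sigma\circ\phi$ is a formal
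meromorphic first integral of $\G_\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $e\in E$. Theorem~\ref{thm:equi} applies to the germ at $e$ of the
foliation by the fibres of $\phi$. Hence $\phi=\gamma\circ F_0$ near $e$,
where $F_0$ is primitive with one-dimensional fibres and
$\gamma\colon(Y,o)\to(S,\phi(e))$ is finite. If $\gamma$ had a ramification
curve, its preimage by $F_0$ would be a hypersurface of critical points of
$\phi$. So $\gamma$ is an unramified covering over a punctured ball of
$\C^2$, and is an isomorphism. By the last assertion of
Theorem~\ref{thm:equi}, the given first integral is, near $e$, the pull-back
of a unique meromorphic germ at $\phi(e)$. These germs glue along $C$,
because $\phi$ is open and $E\to C$ is a homeomorphism.

(b) The product $m\cdot(\sigma\circ\phi)$ is a formal function along the
exceptional divisor of $\widetilde W$, for small $w$. Write it as
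$\sum_kb^kc_k(s,w)$. Regularity in the second chart shows that $c_k$ is a
polynomial in $s$ of degree at most $k$, so this is a power series in
$(a,b,w)$. Locally along the exceptional divisor, $\sigma\circ\phi$ is
approximated to any order by pull-backs of convergent sections. Hence it is
a first integral.
\end{proof}

\subsection{The polynomial example}

The map $\nu(a,b)=(a^2b,a^3,b^3)$ parametrizes the cubic
$\{x_0^3=x_1^2x_2\}\subset\Pp^2$, whose cusp is at $s=0$. Let $S$ be the
blow-up of $\Pp^2$ at the nine points $p_j$ of the cubic given by $s=-j$.
Let $L_j$ be the exceptional curves, and $C$ the strict transform of the
cubic. Put $P_w=(1,w,w)$ and
\[
\phi=[\,\nu(a,b)+\beta(a,b)P_w\,]=[\,\nu(s,1)+\tau\beta(s,1)P_w\,].
\]

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item $(S,C)$ is a cuspidal pair, and $S\setminus C$ contains no compact
curve.
\item On a neighbourhood of the whole of $H$, the map $\phi$ lifts to a
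holomorphic map to $S$, with $\phi^*L_j=\{s=-j\}$, whose critical set has
codimension at least two. In particular it is a presentation of $(S,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $C\cdot C=0$. Suppose that
$\Oc_{\Pp^2}(d)\otimes\Oc(-\sum m_jL_j)$, with $d>0$ and $m_j\geq0$, is
trivial on $C$. Then $\sum m_j=3d$, and $\Oc(d)$ has a section on the cubic
with divisor $\sum m_jp_j$. Divided by $x_2^d$, this section is a constant
multiple of $\prod(s+j)^{m_j}$. But that polynomial has a nonzero derivative
at $s=0$, so it does not belong to the local ring $\C\{s^2,s^3\}$ of the
cusp. This contradiction applies to $\Oc(kC)$, $k\geq1$, and to the line
bundle of a compact curve disjoint from $C$.

(b) The map is holomorphic near $H$ in both charts, and restricts to $[\nu]$
on $H$. It sends $\{s=-j\}$ to $p_j$, and $[\nu]$ is an immersion at $s=-j$.
Hence, near $H$, the pull-back of the ideal of $p_j$ is generated by $s+j$,
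and $\phi$ lifts as stated.

Write $\tilde\nu=\nu+\tau\beta P_w$. Where $\tau\beta\neq0$, the vectors
$\partial_\tau\tilde\nu$ and $\partial_w\tilde\nu$ span the plane
$\{x_1=x_2\}$. The form $x_1-x_2$ takes the values $s^3-1$ and $3s^2$ on
$\tilde\nu$ and $\partial_s\tilde\nu$, and these do not vanish together. So
$\phi$ is a submersion there; the same argument works in the second chart.
It remains to consider the general points of $H$ and of $\{s=-j\}$. With
primes denoting $\partial_s$,
\[
\det(\nu,\nu',P_w)=-3s^2+w(2s+s^4).
\]
This is not identically zero, so $\phi$ is a submersion at the general point
of $H$. Nor does it vanish identically for $s=-j$. The restriction
$\{s=-j\}\to L_j$, which is the direction of $\nu'+\tau\beta'P_w$ modulo
$\nu$, is therefore non-constant. Since $\phi^*L_j$ is reduced, $\phi$ is a
submersion at the general point of $\{s=-j\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}(a)]
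The first two rational functions in the statement are the affine coordinates
of $\phi$. Let $v$ be a vector field generating $\G_\phi$, and
$m=(a+b)^2/(a+2b)$. The foliation of the statement is spanned by
\[
X=v-\frac{v(m)}m\,z\,\partial_z .
\]
Put $\Lambda=2L_1-L_2$, so that $\Lambda\cdot C=1$. On $\widetilde W$, the
divisor $\dv(m)$ is the sum of $\phi^*\Lambda$ and the exceptional divisor.

\emph{Formal first integrals.} Let $\sigma_0,\sigma_1,\sigma_2$ be given by
Lemma~\ref{lem:cusp}(b) for $\Oc(2\Lambda)$. By
Proposition~\ref{prop:pres}(b),
\[
\hat u_i=(zm)^2\,(\sigma_i\circ\phi),\qquad i=0,1,2,
\]
are formal power series and first integrals of $X$. The quotients
$\hat u_1/\hat u_0$ and $\hat u_2/\hat u_0$ are independent and do not
involve $z$, whereas $\partial_z\hat u_0\neq0$. Hence the $\hat u_i$ are
independent.

\emph{Holomorphic first integrals.} Let $u=\sum_ku_k(a,b,w)z^k$ be a
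holomorphic first integral with $u(0)=0$, and suppose that $u_k\neq0$ for
some $k$. The equation $X(u)=0$ gives $v(u_k/m^k)=0$. By
Proposition~\ref{prop:pres}(a), the product of the six $\mu_6$-conjugates of
$u_k/m^k$ equals $\Psi\circ\phi$ for a nonzero meromorphic germ $\Psi$ along
$C$. The divisor $\phi^*(\dv\Psi+6k\Lambda)$ is effective off $H$.

Since $\phi$ is open and $\phi(E)=C$, the preimage of any curve other than
$C$ through a point of $C$ has a component, different from $H$, which meets
$E$. The same is true of $C$ itself, because $\phi^*C\cdot E=C\cdot C=0$
while $H\cdot E=-6$. Therefore $\dv\Psi+6k\Lambda\geq0$ near $C$. By
Lemmas~\ref{lem:cusp}(a), \ref{lem:S}(a) and \ref{S4}, $\Psi$ extends to a
section of $\Oc(6k\Lambda)$ on $S$. It is then a holomorphic function on
$\Pp^2\setminus\{p_1\}$, hence a constant. But $\Psi$ vanishes on $L_2$ if
$k>0$, and on $C$ if $k=0$. This contradiction shows that $u=0$.
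\end{proof}

\subsection{The meromorphic example}

\begin{proof}[Proof of Theorem~\ref{thm:div}(b)]
We reglue the preceding pair by means of the odd function
$\delta(r)=\sum_{k\geq1}r^{3^k}$, which has the unit circle as its natural
boundary.

\emph{Step 1: the surface.} We use the affine coordinates
$t=(x_1-x_2)/x_0$ and $\zeta=x_1/x_0$. On $C$ we have $t=s-s^{-2}$ and
$\zeta=s$. The function $t|_C$ has a simple critical point at
$s_*=-2^{1/3}$, with value $t_*$. Near it, let $r$ be a coordinate on $C$
with $t=t_*+r^2$; then $s=s(r)$ is an algebraic function. For small
$\epsilon>0$, let $S'$ be the germ of $\C^2$ along the embedded disc
\[
\{(t_*+r^2,\ s(r)+\delta(r)):\ |r|<2\epsilon\},
\]
and $S''$ the germ of $S$ along $C\setminus\{|r|\leq\epsilon\}$. Along the
annulus $\epsilon<|r|<2\epsilon$, the function $r$ extends to $S''$ as a
branch of $\sqrt{t-t_*}$. Glue $S''$ to $S'$ along this annulus by
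\[
(t,\zeta)\longmapsto\bigl(t,\ \zeta+\delta(\sqrt{t-t_*})\bigr).
\]
We obtain a germ of surface $S_\delta$ along a copy of $C$. The gluing
preserves $t$, $\partial_\zeta$ and $dt\wedge d\zeta$, which are thus
meromorphic on $S_\delta$. The divisor of $dt\wedge d\zeta$ does not meet
the disc, and it is the same as in $S$. By adjunction, $N_C$ is unchanged,
so $(S_\delta,C)$ is a cuspidal pair.

\emph{Step 2: a presentation.} In the coordinates $(t,\zeta)$ we have
$\phi=(T,\chi+w\theta)$, where, with $\beta=\beta(s,1)$,
\[
T=\frac{s^3-1}{s^2+\tau\beta},\qquad\chi=\frac{s^3}{s^2+\tau\beta},\qquad
\theta=\frac{\tau\beta}{s^2+\tau\beta}.
\]
Near $(s,\tau)=(s_*,0)$, both $\theta/\tau$ and $\partial_\tau T$ are units.
Regard $r$ as a function of $s$. Over the annulus, the function
\[
c(s,\tau)=\bigl(\delta(\sqrt{T-t_*})-\delta(r)\bigr)/\theta
\]
is holomorphic. After slightly shrinking the annulus, Cauchy's formula in
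the variable $s$ gives $c=c'-c''$, where $c'$ is holomorphic over the disc
and $c''$ over the complement of the inner disc, for small $\tau$. This
includes $s=\infty$, since $\tau=\tau's'^6$. Define
\[
\phi_\delta=\bigl(T,\ \chi+\delta(r)+(w+c')\theta\bigr)\in S',\qquad
\phi_\delta=\phi(s,\tau,w+c'')\in S''
\]
over these two regions respectively. The two expressions correspond under
the gluing. The map $\phi_\delta$ sends $H$ to $C$ and restricts to the
normalization on $E$.

Over the second region, its critical set has codimension at least two by
Lemma~\ref{lem:S}(b). Over the disc, its Jacobian in $(\tau,w)$ is
$\theta\,\partial_\tau T$, which vanishes only on $H$. On $H$, its Jacobian
in $(s,\tau)$ is an affine function of $w$ with slope
$\partial_sT\,\partial_\tau\theta\not\equiv0$. So $\phi_\delta$ is a
presentation. Let $\G=\G_{\phi_\delta}$. By Lemma~\ref{lem:cusp}(b) and
Proposition~\ref{prop:pres}(b), with $\Lambda=2L_1$ and $m=(a+b)^2$, the
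germ $\G$ has two independent formal meromorphic first integrals.

\emph{Step 3: every meromorphic first integral $u$ of $\G$ satisfies
$du\wedge dT=0$.} Suppose not. Since $u$ is algebraic over the field
generated by the elementary symmetric functions of its $\mu_6$-conjugates,
one of these functions is also independent of $T$. By
Proposition~\ref{prop:pres}(a), there is a meromorphic germ $f$ on
$S_\delta$ along $C$ with $\partial_\zeta f\neq0$. Put
$g=1/\partial_\zeta f$. By Lemma~\ref{lem:cusp}(a) and \ref{S4}, the field
$\C(t,f,g)$ has transcendence degree two. Let $A$ be a smooth projective
model of it on which $t$ is a morphism, and let
$\psi\colon S_\delta\dashrightarrow A$ be the induced meromorphic map.

The rational form $\Omega=g\,df$ on $A$ satisfies $\psi^*\Omega=d\zeta$
along the fibres of $t$. The image $\psi(C)$ is an algebraic curve on which
$t$ is non-constant. The restriction of $\Omega$ to a general fibre of $t$
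has no pole on $\psi(C)$, because a pole would persist in the pull-back
$d\zeta$. For general small $r$, join the points of $C$ with parameters $-r$
and $r$ by a segment $\gamma_r$ in the line $\{t=t_*+r^2\}$ of $S'$. For the
same reason, the path $\psi(\gamma_r)$ avoids the poles of $\Omega$ on its
fibre, and
\begin{equation}\label{eq:abel}
\int_{\psi(\gamma_r)}\Omega=s(r)-s(-r)+2\delta(r).
\end{equation}
Outside finitely many values of $t$, the surface $A$, together with the
disjoint curves formed by $\psi(C)$ and by the fibrewise poles of $\Omega$,
is a locally trivial smooth fibration. So the path $\psi(\gamma_r)$, whose
ends lie on $\psi(C)$, can be transported along any path avoiding these
values. Hence the left side of \eqref{eq:abel} continues analytically along
every path in the $r$-plane avoiding a finite set. The same holds for the
algebraic functions $s(\pm r)$, and therefore for $\delta$. This is
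impossible, since $\delta$ has a natural boundary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:table}]
The positive assertions are Theorem~\ref{thm:two} for $q=2$, and
\cite{MM80,CM82} for $q=1$. Let $q\geq3$. On
$\C^4\times\C^{q-3}\times\C^{n-q-1}$, take the foliation spanned by that of
Theorem~\ref{thm:div}(a) and the coordinate vector fields of the last
factor. It has $q$ independent formal first integrals, while its holomorphic
first integrals depend only on the middle factor. For $q\geq2$, the same
construction on $\C^3\times\C^{q-2}\times\C^{n-q-1}$, starting from
Theorem~\ref{thm:div}(b), gives $q$ independent formal meromorphic first
integrals and at most $q-1$ independent meromorphic ones.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{And63} A.~Andreotti, Th\'eor\`emes de d\'ependance alg\'ebrique sur
les espaces complexes pseudo-concaves, \emph{Bull. Soc. Math. France} 91
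(1963), 1--38.

\bibitem{Ard15} J.~Ardila, On first integrals of holomorphic foliations,
arXiv:1502.01901.

\bibitem{BCR21} A.~Belotto da Silva, O.~Curmi, G.~Rond, A proof of
A.~Gabrielov's rank theorem, \emph{J. \'Ec. polytech. Math.} 8 (2021),
1329--1396.

\bibitem{BKRR21} A.~Belotto da Silva, M.~Klime\v s, J.~Rebelo, H.~Reis, A
remark on first integrals of vector fields, arXiv:2110.13072.

\bibitem{BM88} E.~Bierstone, P.~Milman, Semianalytic and subanalytic sets,
\emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{CM82} D.~Cerveau, J.-F.~Mattei, \emph{Formes int\'egrables
holomorphes singuli\`eres}, Ast\'erisque 97 (1982).

\bibitem{CLPT18} B.~Claudon, F.~Loray, J.~V.~Pereira, F.~Touzet, Compact
leaves of codimension one holomorphic foliations on projective manifolds,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018), 1457--1506.

\bibitem{Gab73} A.~M.~Gabrielov, Formal relations between analytic
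functions, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 1056--1090.

\bibitem{Gra58} H.~Grauert, On Levi's problem and the imbedding of
real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.

\bibitem{Gra60} H.~Grauert, Ein Theorem der analytischen Garbentheorie und
die Modulr\"aume komplexer Strukturen, \emph{Publ. Math. IH\'ES} 5 (1960),
5--64.

\bibitem{Gra62} H.~Grauert, \"Uber Modifikationen und exzeptionelle
analytische Mengen, \emph{Math. Ann.} 146 (1962), 331--368.

\bibitem{HM68} H.~Hironaka, H.~Matsumura, Formal functions and formal
embeddings, \emph{J. Math. Soc. Japan} 20 (1968), 52--82.

\bibitem{Kau69} B.~Kaup, \"Uber offene analytische \"Aquivalenzrelationen
auf komplexen R\"aumen, \emph{Math. Ann.} 183 (1969), 6--16.

\bibitem{KU24} T.~Koike, T.~Uehara, Neighborhood of a rational curve with an
ordinary cusp, arXiv:2407.01877.

\bibitem{Mal77} B.~Malgrange, Frobenius avec singularit\'es, 2. Le cas
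g\'en\'eral, \emph{Invent. Math.} 39 (1977), 67--89.

\bibitem{MM80} J.-F.~Mattei, R.~Moussu, Holonomie et int\'egrales
premi\`eres, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 13 (1980), 469--523.

\bibitem{Nag59} M.~Nagata, On the 14-th problem of Hilbert, \emph{Amer. J.
Math.} 81 (1959), 766--772.

\bibitem{PR14} S.~Pinheiro, H.~Reis, Topological aspects of completely
integrable foliations, \emph{J. Lond. Math. Soc.} 89 (2014), 415--433.

\bibitem{Ree58} D.~Rees, On a problem of Zariski, \emph{Illinois J. Math.} 2
(1958), 145--149.

\bibitem{RS26} F.~Reis, B.~Sc\'ardua, Growth of leaf counts and a
logarithmic criterion for holomorphic first integrals of foliation germs,
arXiv:2611.35943.

\bibitem{Sca16} B.~Sc\'ardua, A swift introduction to holomorphic foliations
with singularities, arXiv:1611.06363.

\bibitem{Ser55} J.-P.~Serre, Un th\'eor\`eme de dualit\'e, \emph{Comment.
Math. Helv.} 29 (1955), 9--26.

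\bibitem{Suz74} M.~Suzuki, Sur les relations d'\'equivalence ouvertes dans
les espaces analytiques, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 7 (1974),
531--541.

\bibitem{Ued83} T.~Ueda, On the neighborhood of a compact complex curve with
topologically trivial normal bundle, \emph{J. Math. Kyoto Univ.} 22 (1983),
583--607.

\bibitem{Zar54} O.~Zariski, Interpr\'etations alg\'ebrico-g\'eom\'etriques
du quatorzi\`eme probl\`eme de Hilbert, \emph{Bull. Sci. Math.} 78 (1954),
155--168.

\end{thebibliography}
\end{document}
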